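# Compact systems of balls without projections or retractions from the bidual

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lindenstrauss asked in 1964 whether a Banach space must be 1-complemented in its bidual if its closed balls form a compact system. We answer negatively. There is a separable space with this property whose unit ball is not even a uniform retract of the bidual ball. We also construct three separable spaces that are not Lipschitz retracts of their biduals. The first is 1-complemented in each of its finite-dimensional extensions in the bidual, the second is a uniform retract of its bidual, and the third has all its duals separable.

## 1. The problem and the results

All spaces are real. A Banach space $X$ has the *finite–infinite intersection property* $IP_{f,\infty}$ if every family of closed balls with the finite intersection property has a common point. Graf, Luschgy and Pagès [GLP] call such spaces admissible. They prove that in such a space every Radon random vector with a finite $r$-th moment has $L^r$-optimal quantizers at every level.

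They verify admissibility by finding a point in $X^{**}$ and pulling it back to $X$. Suppose that

$$\forall z\in X^{**}\ \ \exists u\in X\ \ \forall x\in X:\qquad \|u-x\|\le\|z-x\|. \tag{1}$$

Given balls in $X$ with the finite intersection property, the corresponding weak\*-compact balls in $X^{**}$ share a point $z$. The point $u$ from (1) then lies in all the original balls. In fact (1) is equivalent to $IP_{f,\infty}$ ([L1, Theorem 5.9], [GLP, Proposition 2]).

A norm-one projection $X^{**}\to X$ gives (1). The converse is an old question.

**Problem** (Lindenstrauss [L1]; see also [G, GK1, BD]). Does $IP_{f,\infty}$ imply that $X$ is 1-complemented in $X^{**}$?

### Previous results

The answer is positive under additional hypotheses, for example for separable spaces not containing $\ell_1$ [G, GK1]. Bandyopadhyay and Dutta [BD] gave further sufficient conditions. The analogous implication fails if $X^{**}$ is replaced by an arbitrary superspace [L3, BD].

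Lindenstrauss [L2] also asked whether every Banach space is a Lipschitz retract of its bidual. Kalton [K2] found a nonseparable $X$ for which $B_X$ is not a uniform retract of $B_{X^{**}}$. A recent preprint of Suárez [Su] obtains separable $\mathcal L_\infty$-spaces with the same defect, using Kalton's property $Q$. The existence of a separable counterexample to this second question is therefore not claimed as new here.

### New results

**Theorem 1.**

(a) There is a separable space $X$ with $IP_{f,\infty}$ admitting no uniformly continuous retraction of $B_{X^{**}}$ onto $B_X$. It is an $\ell_1$-sum of spaces isomorphic to $\ell_1$.

(b) There is a closed subspace of $\ell_1$ that has $IP_{f,\infty}$ in the inherited norm and is not complemented in its bidual.

Either part settles the Problem. In (a) there is no bounded projection, and no uniformly continuous retraction, of $X^{**}$ onto $X$, since either could be composed with the radial retraction onto $B_X$.

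One might hope to repair the implication by pulling back several points at once, linearly. Say that $X$ has $(P_d)$ if, for each subspace $F\subset X^{**}$ with $\dim F\le d$, there is a contractive projection of $X+F$ onto $X$. Clearly $(P_1)$ implies (1).

**Theorem 2.** For each of the following properties, there is a separable Banach space $X$ that has the property and is not a Lipschitz retract of $X^{**}$.

(a) $X$ has $(P_d)$ for every $d$.

(b) $X^*$ is separable, and there is a uniformly continuous retraction of all of $X^{**}$ onto $X$.

(c) All iterated duals of $X$ are separable.

Lindenstrauss [L2] proved that a uniform retraction onto a closed subspace can be replaced by a Lipschitz one, provided that the subspace is a Lipschitz retract of its own bidual (see [So, Theorem 2.9] and the discussion there). Part (b) shows that this proviso cannot be dropped.

The examples of Kalton and Suárez cited above satisfy neither (b) nor (c): they admit no uniform retraction, and their biduals are nonseparable. To my knowledge, all parts of both theorems are new.

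### Method

We follow the pull-back scheme of [GLP]. In their Proposition 3(a), a point is moved into a subspace at the cost of its distance to that subspace, which loses a factor of 2. We arrange for the singular part of a bidual element to pay exactly for such a correction. The correction is a norm-preserving lift through a quotient map. We then choose quotient maps for which these lifts exist individually but cannot be chosen regularly, even approximately.

Sections 2 and 3 prove Theorem 1. Sections 4 and 5 prove Theorem 2.

## 2. Pulling points back from the bidual

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. The modulus of continuity of a map $R$ is
$$\omega_R(t)=\sup\{\|Rz-Rz'\|:\|z-z'\|\le t\}.$$

**The $L$-projection.** Let $Y=(\sum Y_n)_1$ with each $Y_n$ reflexive. An element $z\in Y^{**}$ has coordinates $z_n\in Y_n$. Taking biduals of finite $\ell_1$-decompositions gives
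$$\|z\|=\sum_{n\le N}\|z_n\|+\Big\|z-\sum_{n\le N}z_n\Big\|.$$
Hence $Lz=\sum_n z_n$ defines a projection of $Y^{**}$ onto $Y$, and

$$\|y+s\|=\|y\|+\|s\|\qquad(y\in Y,\ s\in\ker L). \tag{2}$$

**The renorming.** Given a bounded operator $Q:Y\to W$ between Banach spaces and $0<\eta\le1$, let $Y_\eta$ be $Y$ with the equivalent norm
$$|y|_\eta=\eta\|y\|+\|Qy\|.$$
The use of such renormings against retractions is due to Kalton [K2]. The map $y\mapsto(\eta y,Qy)$ embeds $Y_\eta$ isometrically into $Y\oplus_1W$. Its second adjoint is also isometric, so the norm of $Y_\eta^{**}$ is

$$|z|_\eta=\eta\|z\|+\|Q^{**}z\|. \tag{3}$$

**Lemma 3.** Let $Y$ be an $\ell_1$-sum of reflexive spaces, let $W$ be a dual space, and let $Q:Y\to W$ be a contraction. Suppose that every subspace $G\subset W$ with $\dim G\le d$ admits a linear contraction $\sigma_G:G\to Y$ with $Q\sigma_G=I_G$. Then every $Y_\eta$ has $(P_d)$.

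*Proof.* Let $P:W^{**}\to W$ be a contractive projection, and let $F\subset Y^{**}$ have dimension at most $d$. Replacing $F$ by $(I-L)F$ does not change $Y+F$, so assume $F\subset\ker L$. Put $G=PQ^{**}F$ and
$$\Pi(y+s)=y+\sigma_GPQ^{**}s\qquad(y\in Y,\ s\in F).$$
This is a linear projection onto $Y$. By (2),
$$\|\Pi(y+s)\|\le\|y\|+\|s\|=\|y+s\|.$$
Also $Q\Pi(y+s)=PQ^{**}(y+s)$. Thus $\Pi$ increases neither term of (3). ∎

**Lemma 4.**

(i) Property $(P_d)$ passes to $\ell_1$-sums.

(ii) Let $X$ be an $\ell_p$-sum or $c_0$-sum of spaces $X_i$. A retraction $X^{**}\to X$ induces retractions $X_i^{**}\to X_i$ with no larger modulus of continuity. The same holds for retractions of unit balls.

*Proof.* Let $p_i:X\to X_i$ be the coordinate maps.

For (i), we have $\sum_i\|p_i^{**}z\|\le\|z\|$ for $z\in X^{**}$. Choose contractive projections $\Pi_i:X_i+p_i^{**}F\to X_i$ and put $\Pi z=(\Pi_ip_i^{**}z)_i$ for $z\in X+F$.

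For (ii), restrict the retraction to the canonical copy of $X_i^{**}$, or of its ball, and compose with $p_i$. ∎

**Limits of local lifts.** Suppose that $E_1\subset E_2\subset\cdots$ are finite-dimensional subspaces with dense union in $W$, and that $j_n:E_n\to Y$ are linear contractions with $Qj_n=I_{E_n}$. Then $\tau x=w^*\text{-}\lim_{n,\mathcal U}j_nx$ is defined on $\bigcup E_n$ and extends to an operator

$$\tau:W\to Y^{**},\qquad\|\tau\|\le1,\qquad Q^{**}\tau x=x. \tag{4}$$

## 3. Proof of Theorem 1

Let $[\mathbb N]^k$ be the set of increasing $k$-tuples. A pair $\bar n,\bar m\in[\mathbb N]^k$ is *interlaced* if $n_1<m_1<\dots<n_k<m_k$. It is *separated* if $n_k<m_1$.

The next lemma is a form of Krivine–Maurey stability [KM]. Its use as a nonlinear obstruction goes back to Raynaud [R] and Kalton [K1].

**Lemma 5.** Let $Y$ be an $\ell_1$-sum of finite-dimensional spaces, and let $f:[\mathbb N]^k\to Y$ be bounded. Then
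$$\inf_{\text{separated}}\|f(\bar n)-f(\bar m)\|\le\sup_{\text{interlaced}}\|f(\bar n)-f(\bar m)\|.$$

*Proof.* If $(y_n)$ is bounded and tends to zero coordinatewise along $\mathcal U$, then

$$\lim_{\mathcal U}\|y+y_n\|=\|y\|+\lim_{\mathcal U}\|y_n\|\qquad(y\in Y). \tag{5}$$

This is clear for finitely supported $y$ and follows in general by density.

Put $f_k=f$, and let $f_{i-1}(n_1,\dots,n_{i-1})\in Y$ be the coordinatewise $\mathcal U$-limit of $f_i$ in its last variable. Then $h_i=f_i-f_{i-1}$ is coordinatewise $\mathcal U$-null in its last variable, and
$$f(\bar n)-f(\bar m)=\sum_{i=1}^kh_i(n_1,\dots,n_i)-\sum_{i=1}^kh_i(m_1,\dots,m_i).$$

Order the $2k$ variables in either the interlaced or the separated pattern. Take the iterated $\mathcal U$-limit of the norm of this expression, starting with the largest variable. At each step, the largest remaining variable occurs in just one of the summands still inside the norm, and (5) splits that summand off. For both patterns the result is
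$$2\sum_{i=1}^k\lim_{n_1,\mathcal U}\cdots\lim_{n_i,\mathcal U}\|h_i(n_1,\dots,n_i)\|.$$
This common value is at least the infimum and at most the supremum in the statement. ∎

### Proof of part (a)

**Step 1: a dual norm on $\ell_1$.** Fix $k$. Let $D\subset\ell_1=c_0^*$ consist of all $\{-1,0,1\}$-valued sequences that have at most $2k$ nonzero entries and whose successive nonzero entries have opposite signs.

The set $D$ is countable, symmetric and bounded. It is coordinatewise closed, because any violation of its definition is witnessed by finitely many coordinates. Hence it is weak\*-compact.

Since every probability measure on $D$ is atomic, the set
$$\widehat D=\Big\{\sum_{v\in D}\lambda_vv:\lambda_v\ge0,\ \sum_v\lambda_v=1\Big\}$$
is the image of all probability measures on $D$ under the weak\*-continuous barycentre map. It is therefore weak\*-compact. It is also convex and symmetric, and $B_{\ell_1}\subset\widehat D\subset2kB_{\ell_1}$.

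Thus $\widehat D$ is the unit ball of an equivalent dual norm on $\ell_1$. Call the resulting space $W_k$.

**Step 2: the intersection property.** Put
$$E_n=\operatorname{span}(e_1,\dots,e_n)\subset W_k,\qquad Y=\Big(\sum_nE_n\Big)_1,\qquad Q(y_n)=\sum_ny_n.$$
Each $E_n$ is $2k$-isomorphic to $\ell_1^n$, so $Y$ is isomorphic to $\ell_1$.

Given $\sum\lambda_vv\in\widehat D$, place each term $\lambda_vv$ in a summand $E_n$ containing $v$. This shows that $Q$ maps the *closed* unit ball of $Y$ onto that of $W_k$. Lemma 3 applies with $d=1$, so $X_{k,\eta}:=Y_\eta$ has $(P_1)$.

**Step 3: the obstruction.** We claim that the modulus $\omega$ of any retraction $R:B_{X_{k,\eta}^{**}}\to B_{X_{k,\eta}}$ satisfies

$$\frac12\le2\omega(\eta)+\frac{\omega(1/k)}{\eta}. \tag{6}$$

Let $j_n:E_n\to Y$ be the coordinate inclusions, and let $\tau$ be given by (4). Put
$$x(\bar n)=\frac1{2k}\sum_{i=1}^ke_{n_i}\in W_k.$$
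Then $\|x(\bar n)\|\le1/2$. For interlaced pairs, $2k(x(\bar n)-x(\bar m))\in D$, so
$$\|x(\bar n)-x(\bar m)\|\le\frac1{2k}.$$
The sum of the first $n_k$ coordinates has absolute value at most 1 on $D$, and hence is a functional of norm at most 1 on $W_k$. For separated pairs it gives
$$\|x(\bar n)-x(\bar m)\|\ge\frac12.$$

By (3) and (4), both $\tau x(\bar n)$ and $j_{n_k}x(\bar n)$ have $|\cdot|_\eta$-norm at most 1. They have the same image under $Q^{**}$, so their $|\cdot|_\eta$-distance is at most $\eta$. The second point is fixed by $R$. Hence the bounded map $f(\bar n)=R\tau x(\bar n)\in Y$ satisfies
$$\|Qf(\bar n)-x(\bar n)\|\le|f(\bar n)-j_{n_k}x(\bar n)|_\eta\le\omega(\eta).$$

As $\|Q\|\le1$, separated pairs satisfy
$$\|f(\bar n)-f(\bar m)\|_Y\ge\tfrac12-2\omega(\eta).$$
Interlaced pairs satisfy $|\tau x(\bar n)-\tau x(\bar m)|_\eta\le1/k$, and therefore
$$\|f(\bar n)-f(\bar m)\|_Y\le\omega(1/k)/\eta.$$
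Lemma 5 now gives (6).

**Step 4: summation.** Let
$$X=\Big(\sum_{k,m\ge1}X_{k,1/m}\Big)_1.$$
By Lemma 4(i), $X$ has $(P_1)$, hence $IP_{f,\infty}$. By Lemma 4(ii), the modulus of any retraction $B_{X^{**}}\to B_X$ satisfies (6) for all $k$ and all $\eta=1/m$.

If the retraction were uniformly continuous, letting $k\to\infty$ would give $\omega(1/m)\ge1/4$ for every $m$. This is a contradiction. ∎

### Proof of part (b)

Let $\Delta$ be the countable set of eventually constant $\pm1$-sequences, and let $c$ be the space of convergent sequences. Define the contraction $Q:\ell_1(\Delta)\to c$ by $Qe_v=v$.

For $x\in B_c$, with the convention $\operatorname{sign}0=1$,
$$x_n=\frac12\int_{-1}^1\operatorname{sign}(x_n-t)\,dt.$$
The sequence $(\operatorname{sign}(x_n-t))_n$ belongs to $\Delta$ whenever $t\ne\lim x_n$. So $x$ is a countable convex combination of elements of $\Delta$, and $Q$ maps the closed unit ball onto $B_c$.

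Let $X=\ker Q$ and $z\in X^{**}\subset\ker Q^{**}$. Write $z=y+s$ as in (2). Then $Qy=-Q^{**}s$, so there is $y'\in\ell_1(\Delta)$ with $Qy'=Qy$ and $\|y'\|\le\|s\|$. The point $u=y-y'$ lies in $X$, and
$$\|u-x\|\le\|y-x\|+\|s\|=\|z-x\|\qquad(x\in X).$$
Thus (1) holds.

Lindenstrauss's lifting principle (see [KP]) states that if the kernel of a bounded linear surjection is complemented in its bidual, then every operator from $L_1[0,1]$ into the target lifts through the surjection.

If $X$ were complemented in $X^{**}$, the Rademacher coefficient operator
$$T:L_1[0,1]\to c,\qquad Tg=\Big(\int gr_n\Big)_n,$$
would therefore factor through $\ell_1$. But $(r_n)$ is weakly null and $\|Tr_n\|=1$. This contradicts the Schur property of $\ell_1$. ∎

## 4. An obstruction to Lipschitz approximation

For Theorem 2 we need a reflexive space on which finite-rank Lipschitz maps miss the identity by a fixed amount, however large the prescribed Lipschitz bound is.

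**Proposition 6.** There are an $\ell_2$-sum $H$ of a sequence of finite-dimensional spaces and a closed subspace $U\subset H$ such that $W=U^*$ has the following property. For every $K$ there is a compact set $\Gamma\subset B_W$ such that each $K$-Lipschitz map $f:W\to W$ with range in a finite-dimensional subspace satisfies
$$\sup_{x\in\Gamma}\|f(x)-x\|\ge\tfrac16.$$

The construction is a variant of the trace method of Enflo [E] and Szankowski [Sz]. We linearize by averaging derivatives, as in [GK2]. The additional point is that the averaging magnifies the error by only an absolute constant.

*Proof.* **Step 1: the space.** Give $\Omega=\{0,1\}^{\mathbb N}$ its fair product measure, with coordinates $\xi_1,\xi_2,\dots$. For $n\ge0$, let $V_n$ be the space of functions of $\xi_1,\dots,\xi_n$. Write $\langle g,h\rangle=\mathbb E(gh)$.

For $l\ge0$, let $\mathbb E_l$ integrate out the coordinates whose index is congruent to $l$ modulo 8. Put
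$$\|h\|_{(l)}=\big\|\mathbb E_l|h|\big\|_2.$$
These are lattice norms, and $\|h\|_1\le\|h\|_{(l)}\le\|h\|_2$.

Let $\chi_n^b$ be the indicator of $\{\xi_{n+1}=b\}$, for $b=0,1$. For a finitely supported sequence $v=(v_n)_{n\ge0}$ with $v_n\in V_n$, define
$$A_{3n}v=v_n,\qquad A_{3n+1+b}v=\chi_n^b(v_{n+1}-v_n),\qquad\|v\|^2=\sum_{l\ge0}\|A_lv\|_{(l)}^2.$$
Let $U$ be the completion. The map $v\mapsto(A_lv)_l$ embeds it isometrically into an $\ell_2$-sum $H$ of finite-dimensional spaces. In particular, $U$ is separable and reflexive.

Let $\pi_n=A_{3n}:U\to V_n$, and let $\iota_n:V_n\to U$ be insertion at position $n$. The definitions give

$$\|\iota_nh\|\le\sqrt3\,\|h\|_2,\qquad|\langle h,\pi_nv\rangle|\le\|h\|_\infty\|v\|. \tag{7}$$

**Step 2: traces.** For a bounded operator $T$ on $U$, put $\beta_n(T)=2^{-n}\operatorname{tr}(\pi_nT\iota_n)$.

Below, $a$ ranges over the $2^n$ atoms determined by $\xi_1,\dots,\xi_n$. Partition $\Omega$ into sets $B$ that are unions of atoms, and let $h_B=\sum_{a\subset B}\pm1_a$ with independent random signs. For any operator $M$ on $V_n$,

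$$2^{-n}\operatorname{tr}M=\sum_a\langle1_a,M1_a\rangle=\sum_B\operatorname{Ave}_{\pm}\langle h_B,Mh_B\rangle. \tag{8}$$

The trivial partition and (7) give $|\beta_n(T)|\le\sqrt3\|T\|$. We claim that

$$|\beta_{n+1}(T)-\beta_n(T)|\le18\,\theta_n\|T\|,\qquad\theta_n=2^{-\lfloor n/8\rfloor/2}. \tag{9}$$

Let $J_b:V_n\to V_{n+1}$ be multiplication by $\chi_n^b$, and let $C_b:V_{n+1}\to V_n$ substitute $\xi_{n+1}=b$. Then $J_0C_0+J_1C_1=I$. Write
$$\pi=\pi_n,\qquad\pi'=C_b\pi_{n+1},\qquad\iota=\iota_n,\qquad\iota'=\iota_{n+1}J_b.$$
The difference $\beta_{n+1}(T)-\beta_n(T)$ is the average over $b$ of $2^{-n}\operatorname{tr}(\pi'T\iota'-\pi T\iota)$. Moreover,
$$\pi'T\iota'-\pi T\iota=(\pi'-\pi)T(\iota+\iota')-\pi'T\iota+\pi T\iota'.$$
Up to sign, each term on the right has the form $\Phi T\Psi$. Associate an index $l$ to each:

| $\Phi$ | $\Psi$ | $l$ |
|---|---|---|
| $\pi'-\pi$ | $\iota+\iota'$ | $3n+1+b$ |
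| $\pi'$ | $\iota$ | $3n+3$ |
| $\pi$ | $\iota'$ | $3n$ |

In the first two rows $\Phi=C_bA_l$, and in the third $\Phi=A_l$. So in every row
$$|\langle h,\Phi v\rangle|\le2\,\mathbb E(|h|\,|A_lv|)\qquad(h\in V_n,\ v\in U).$$
The definition of the maps $A_j$ also gives, in every row:

- $A_l\Psi h=0$;
- $A_j\Psi h=0$ unless $3n-2\le j\le3n+5$;
- $|A_j\Psi h|\le|h|$ pointwise for all $j$.

Thus at most seven indices $j$ contribute to $\|\Psi h\|$, and none of them is congruent to $l$ modulo 8.

Partition $\Omega$ into sets $B$ by fixing all $\xi_i$ with $i\le n$ and $i\not\equiv l\pmod 8$. The function $1_B$ does not depend on the coordinates integrated by $\mathbb E_l$, so
$$|\langle h_B,\Phi v\rangle|\le2\,\mathbb E\big(1_B\,\mathbb E_l|A_lv|\big)\le2\,\mathbb P(B)^{1/2}\|v\|.$$
For $j\not\equiv l\pmod 8$ we have $\mathbb E_j1_B\le\theta_n^2$, so $\|1_B\|_{(j)}^2\le\theta_n^2\mathbb P(B)$. Hence
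$$\|\Psi h_B\|\le\sqrt7\,\theta_n\mathbb P(B)^{1/2}.$$
By (8), $2^{-n}|\operatorname{tr}(\Phi T\Psi)|\le2\sqrt7\,\theta_n\|T\|$. Adding the three terms proves (9).

If $T$ has finite rank, then $\beta_n(T)\to0$. This is immediate when its range consists of finitely supported sequences, and follows in general by norm approximation. Summing (9) yields

$$|\beta_n(T)|\le\alpha_n\|T\|\quad\text{for finite-rank }T,\qquad\alpha_n:=18\sum_{j\ge n}\theta_j\longrightarrow0. \tag{10}$$

**Step 3: linearization.** Given $K$, choose $n$ with $K\alpha_n\le1/20$. Put
$$x_a=\langle1_a,\pi_n(\cdot)\rangle\in W,\qquad u_a=\iota_n1_a\in U.$$
Then $\sum_ax_a(u_a)=1$. Every finite-rank operator $S$ on $W$ is the adjoint of one on $U$, so (8) and (10) give

$$\Big|\sum_a(Sx_a)(u_a)\Big|\le\alpha_n\|S\|. \tag{11}$$

For $t\in[-1,1]^{2^n}$, let $x(t)=\sum_at_ax_a$. Let $\Gamma$ be the set of these points. It is compact, and it lies in $B_W$ by (7).

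On the cube, consider the probability density $\rho$ and the functions $s_a$ given by
$$\rho(t)=\prod_a\cos^2\frac{\pi t_a}2,\qquad s_a(t)=-\frac{\partial_a\rho(t)}{\rho(t)}=\pi\tan\frac{\pi t_a}2.$$
The density vanishes on the boundary, and $\int s_a^2\rho\,dt=\pi^2$. By (7) and Cauchy–Schwarz,

$$\int\Big\|\sum_as_a(t)u_a\Big\|\rho(t)\,dt\le\sqrt3\,\pi. \tag{12}$$

Let $f:W\to F$ be $K$-Lipschitz, where $F\subset W$ is finite-dimensional. Choose increasing finite-dimensional subspaces $G_j\supset\Gamma$ with dense union in $W$. Convolution on $G_j$ gives smooth $K$-Lipschitz maps $f_j:G_j\to F$ with $\|f_j-f\|\le1/j$ on $G_j$.

The linear operators
$$S_j=\int Df_j(x(t))\rho(t)\,dt:G_j\to F$$
have norm at most $K$. Integration by parts gives $S_jx_a=\int f_j(x(t))s_a(t)\rho(t)\,dt$.

Since $F$ is finite-dimensional, the pointwise $\mathcal U$-limit of $(S_j)$ exists on $\bigcup G_j$. It extends to an operator $S:W\to F$ with $\|S\|\le K$ and
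$$Sx_a=\int f(x(t))s_a(t)\rho(t)\,dt.$$
Integration by parts also gives $x_a=\int x(t)s_a(t)\rho(t)\,dt$. Put $\delta=\sup_{x\in\Gamma}\|f(x)-x\|$. By (11) and (12),
$$\frac{19}{20}\le\sum_a(x_a-Sx_a)(u_a)=\int\big(x(t)-f(x(t))\big)\Big(\sum_as_a(t)u_a\Big)\rho(t)\,dt\le\sqrt3\,\pi\delta.$$
Hence $\delta\ge1/6$. ∎

From now on, $H$ and $W$ are the spaces of Proposition 6. Recall that $Y$ has the *bounded approximation property* (BAP) if, for some $\lambda$, finite-rank operators of norm at most $\lambda$ approximate the identity uniformly on each compact set.

**Proposition 7.** Let $Y$ have the BAP, and let $Q:Y\to W$ be a bounded linear surjection. Suppose that a bounded operator $\tau:W\to Y^{**}$ satisfies $Q^{**}\tau=I_W$. Then there is $\gamma>0$ such that, for all $0<\eta\le1$, every retraction $Y_\eta^{**}\to Y_\eta$ has Lipschitz constant at least $\gamma/\eta$.

Consequently, no $\ell_p$-sum or $c_0$-sum of the sequence $(Y_{1/m})_{m\ge1}$ is a Lipschitz retract of its bidual.

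*Proof.* Choose $M$ so that each $x\in B_W$ has a preimage $y$ with $\|y\|\le M$. By (3),
$$|\tau x-y|_\eta\le\eta(\|\tau\|+M).$$
Let $R$ be a $\Lambda$-Lipschitz retraction. Then $g=R\tau:W\to Y$ is Lipschitz. Since $Ry=y$,
$$\|Qg(x)-x\|\le\Lambda\eta(\|\tau\|+M)\qquad(x\in B_W).$$

Let $\lambda$ be a BAP constant of $Y$. Take $\Gamma$ from Proposition 6 for $K=\lambda\|Q\|\operatorname{Lip}(g)$. Finite-rank operators $S$ on $Y$ with $\|S\|\le\lambda$ approximate the identity arbitrarily well on the compact set $g(\Gamma)$. Applying Proposition 6 to the maps $QSg$ gives
$$\Lambda\eta(\|\tau\|+M)\ge\tfrac16.$$
The last assertion follows from Lemma 4(ii). ∎

## 5. Proof of Theorem 2

### Part (a)

Let $q:H^*\to W=U^*$ be restriction. For each finite-dimensional $G\subset W$, lift an Auerbach basis by Hahn–Banach. This gives a linear map $\sigma_G:G\to H^*$ with $q\sigma_G=I_G$ and $\|\sigma_G\|\le\dim G$.

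Let $H_d$ be $H^*$ with the norm whose unit ball is
$$\overline{\operatorname{conv}}\Big(B_{H^*}\cup\bigcup_{\dim G\le d}\sigma_G(B_G)\Big).$$
This set lies between $B_{H^*}$ and $dB_{H^*}$, so the norm is equivalent to the original one. The map $q:H_d\to W$ is a contraction. So is $\sigma_G:G\to H_d$ whenever $\dim G\le d$.

Each $H_d$ is separable and reflexive. It has the approximation property, being isomorphic to an $\ell_2$-sum of finite-dimensional spaces. By Grothendieck's theorem, a separable dual with the approximation property has the BAP with constant 1 [LT, Theorem 1.e.15]. Hence $Y=(\sum_dH_d)_1$ has the BAP.

Define $Q:Y\to W$ by $Q(y_d)=\sum_dqy_d$. This is a contractive surjection, and every finite-dimensional subspace of $W$ has a contractive linear lift. By Lemmas 3 and 4(i),
$$X=\Big(\sum_mY_{1/m}\Big)_1$$
has $(P_d)$ for every $d$. By (4) and Proposition 7, it is not a Lipschitz retract of $X^{**}$. ∎

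### Part (b)

We use a theorem of Kalton [K3, Theorem 4.6], in the form also quoted in [GO]: *on a Banach space with separable dual, the identity is the pointwise limit of an equi-uniformly continuous sequence of self-maps with relatively compact ranges.*

Apply this to $W$. Compose the $n$-th map with a Schauder projection on the closure of its range, that is, a continuous map into a finite-dimensional subspace that moves points by at most $1/n$. Each composite is uniformly continuous, and the perturbations tend uniformly to zero. The new sequence is therefore still equi-uniformly continuous.

We obtain equi-uniformly continuous maps $\psi_n:W\to E_n$ with $\psi_n(x)\to x$, where the $E_n$ are increasing finite-dimensional subspaces. Let
$$Y=\{(y_n):y_n\in E_n,\ (y_n)\text{ converges in }W\}$$
with the supremum norm, and put $Qy=\lim y_n$. The map $\sigma(x)=(\psi_n(x))_n$ is a uniformly continuous right inverse of $Q$. Its modulus $\omega_\sigma$ is finite everywhere because $W$ is convex.

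The finite-rank contractions $y\mapsto(y_1,\dots,y_N,y_N,y_N,\dots)$ converge strongly to the identity, so $Y$ has the BAP. The maps $j_nx=(0,\dots,0,x,x,\dots)$, starting at position $n$, are contractive lifts of $E_n$. By (4) and Proposition 7,
$$X=\Big(\sum_mY_{1/m}\Big)_{c_0}$$
is not a Lipschitz retract of its bidual. Both $\ker Q=(\sum E_n)_{c_0}$ and $W$ have separable duals. Hence $Y^*$ and $X^*$ are separable.

It remains to construct a uniform retraction. For any Banach spaces $Z_n$, define, following [L2],
$$r:\Big(\sum Z_n\Big)_\infty\to\Big(\sum Z_n\Big)_{c_0},\qquad r(z)_n=\Big(1-\frac{\limsup_j\|z_j\|}{\|z_n\|}\Big)_+z_n,$$
with $r(z)_n=0$ if $z_n=0$. This is a retraction. It subtracts from $z_n$ its radial projection onto the ball of radius $\limsup_j\|z_j\|$. Radial projection is 2-Lipschitz in the point and 1-Lipschitz in the radius, so $r$ is 4-Lipschitz.

For $z\in Y^{**}$, let $b(z)\in(\sum E_n)_\infty$ be obtained by applying the second adjoints of the coordinate maps. Then $b$ is a linear contraction extending the inclusion of $Y$. Put $\sigma_\eta(x)=\eta^{-1}\sigma(\eta x)$, which is again a right inverse of $Q$. Define
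$$R_\eta z=\sigma_\eta(Q^{**}z)+r\big(b(z)-\sigma_\eta(Q^{**}z)\big)\in Y.$$

If $z\in Y$, the argument of $r$ is a null sequence, so $R_\eta z=z$. For all $z$ we have $QR_\eta z=Q^{**}z$. If $|z-z'|_\eta\le t$, then (3) gives
$$|R_\eta z-R_\eta z'|_\eta\le5\omega_\sigma(\eta t)+4\eta\|z-z'\|+\|Q^{**}(z-z')\|\le5\omega_\sigma(t)+4t.$$

This bound is independent of $\eta$, and $R_\eta0=0$. Applying the maps $R_{1/m}$ coordinatewise therefore gives a uniformly continuous map
$$X^{**}=\Big(\sum_mY_{1/m}^{**}\Big)_\infty\longrightarrow\Big(\sum_mY_{1/m}\Big)_\infty$$
that fixes $X$. Composing it with $r$ gives the required retraction. ∎

### Part (c)

The James–Lindenstrauss theorem [L4] states that *for every separable Banach space $W$ there is a Banach space $Z$ such that $Z^{**}$ has a Schauder basis and $Z^{**}/Z$ is isomorphic to $W$.*

Let $Y=Z^{**}$, and let $Q:Y\to W$ be the resulting surjection with kernel $Z$. The space $Y$ has the BAP because it has a basis.

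Let $\kappa_Z:Z\to Y$ and $\kappa_Y:Y\to Y^{**}$ be the canonical embeddings. The operator $\kappa_Y-\kappa_Z^{**}:Y\to Y^{**}$ vanishes on $Z$. It therefore equals $\tau Q$ for a bounded operator $\tau:W\to Y^{**}$. Since $Q^{**}\kappa_Z^{**}=(Q\kappa_Z)^{**}=0$, we have $Q^{**}\tau=I_W$.

By Proposition 7,
$$X=\Big(\sum_mY_{1/m}\Big)_2$$
is not a Lipschitz retract of its bidual. Finally,
$$Y^{**}=\ker Q^{**}\oplus\tau W\simeq Z^{**}\oplus W=Y\oplus W.$$
As $Y$ is separable and $W$ is separable and reflexive, all iterated duals of $Y$ are separable. The same then holds for the $\ell_2$-sum $X$. ∎
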